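\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmintro}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dei}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{\sc Remark}

\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Sb}{\mathbb{S}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Scal}{\operatorname{Scal}}

\title{Open symplectic manifolds as K\"ahler manifolds of prescribed curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

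\begin{document}

\begin{abstract}
We prove that every symplectic form on an open manifold is the K\"ahler form of a metric whose scalar curvature is any given smooth function. It is the K\"ahler form of an Einstein metric exactly when the first Chern class is a multiple of its cohomology class. Nothing is assumed on the dimension, the topology, the volume or the periods.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

A \emph{K\"ahler structure} on a symplectic manifold $(M,\omega)$ is a complex structure $J$ for which $\omega(\cdot,J\cdot)$ is a Riemannian metric. Almost complex structures with this property always exist. By the Newlander--Nirenberg theorem \cite{NN}, the whole difficulty is to make the Nijenhuis torsion vanish. On a closed manifold this may be impossible \cite{Thurston}, and conditions on the curvature bring further obstructions. We show that on an \emph{open} manifold, one without compact components, the situation is entirely different.\\

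In \cite{Milles}, J. Mill\`es splits integrability into two parts. The Taylor series of $J$ at a point is a homotopy algebra, and these algebras form a flat family over the manifold. This leaves the question of when such families exist. For open manifolds, M. Gromov, P. Landweber and M. Adachi proved that every almost complex structure is homotopic to a complex one in dimension at most $6$ \cite{Gromov, Landweber, Adachi}, and F. Samuelsen treated dimension $8$ \cite{Samuelsen}. C. Qian and Z. Tang have just settled all dimensions \cite{QT}. Their theorem is the closest one to the present work. It involves neither a symplectic form nor a metric.\\

In the symplectic setting, K. Cieliebak and Y. Eliashberg deform Weinstein structures into Stein structures \cite{CE}. The underlying manifolds have no homology above the middle dimension and the forms are exact. Concerning curvature, J. Kazdan and F. Warner realize every function as the scalar curvature of a Riemannian metric on a large class of open manifolds \cite{KW}. For K\"ahler metrics with fixed $\omega$, the scalar curvature is the moment map of A. Fujiki and S. Donaldson \cite{Donaldson}. Our main result says that the domain of this map is not empty and that the map is onto.

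\begin{thmintro}[Theorem \ref{main}]
Let $(M,\omega)$ be an open symplectic manifold and let $s$ be a smooth function on $M$. There is a K\"ahler structure on $(M,\omega)$ whose scalar curvature is $s$.
\end{thmintro}

For instance, every closed connected symplectic manifold is K\"ahler, with any constant scalar curvature, once a single point is removed. We also solve the analogue of Calabi's problem.

\begin{thmintro}[Theorem \ref{einstein}]
Let $(M,\omega)$ be an open symplectic manifold and let $\lambda\in\Rb$. There is a K\"ahler structure on $(M,\omega)$ with Ricci form $\lambda\omega$ if, and only if, $2\pi c_1(M,\omega)=\lambda[\omega]$ in $H^2(M;\Rb)$.
\end{thmintro}

Thus every open symplectic manifold with $c_1=0$ is Ricci-flat K\"ahler. The metrics are not complete in general, and by Myers' theorem they cannot be when $\lambda>0$. We obtain nothing on the existence of complex structures on closed manifolds, nor on the homotopy type of the space of solutions.\\

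The proof has three steps. We first find a complex structure for which $[\omega]$ has type $(1,1)$. Here we adapt the method of Qian and Tang, with a toric stack having infinitely many divisors as a model. We then obtain K\"ahler structures near the codimension one skeleton of $M$. At this point one usually compresses $M$ onto the skeleton, but such a compression preserves neither $\omega$ nor $s$. Instead, we cross the top cells by small bumps, as in Grauert's method \cite{Grauert}, and we wind each bump into a long thin tail. This is an immersed relative of symplectic folding \cite{LM}. The error that it makes in the scalar curvature is locally small in $L^p$, and can be corrected.

\subsection*{Layout}

Section \ref{sec1} collects the definitions and the classical $h$-principles that we use. In Section \ref{sec2}, we construct complex structures with a given $(1,1)$-class. Section \ref{sec3} produces K\"ahler and K\"ahler--Einstein structures near a skeleton. We extend them to the whole manifold in Section \ref{sec4}, where the two theorems are proved. Two appendices contain a lemma on flag manifolds and a lemma on linear elliptic operators.

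\subsection*{Notations}

We write $dd^c=i\partial\bar\partial$ and $\sigma_u:=\sigma+dd^cu$. The Laplace--Beltrami operator is $\Delta$. We denote by $T$ the circle group and by $D$ the group of all roots of unity, with the discrete topology. The groups $U$ and $T^\infty$ are the increasing unions of the $U(m)$ and of the $T^m$. We use $c$ for constants which may change from line to line.

\subsection*{Conventions}

Manifolds are smooth, Hausdorff and second countable, and $M$ has dimension $2n\geq 2$. Since its components can be treated separately, we assume that $M$ is connected. A property holds \emph{near} a set when it holds on some open neighborhood of it. In Section \ref{sec2}, fibers and fiber products of spaces are taken in the homotopical sense.

\section{K\"ahler structures}\label{sec1}

We recall some formulas of K\"ahler geometry and the language of Haefliger structures. We then state the flexibility theorems on which we rely.

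\subsection{Curvature}

A volume form $\mu$ on a complex manifold has a \emph{Ricci form} $\Ric(\mu):=-dd^c\log(\mu/|dz|^2)$, where $z$ is any holomorphic chart. This is a closed real $(1,1)$-form in the class $2\pi c_1$. The Ricci form of a K\"ahler form $\sigma$ is $\Ric(\sigma):=\Ric(\sigma^n)$, and its scalar curvature is $\Scal(\sigma)=2\operatorname{tr}_\sigma\Ric(\sigma)$. The operator $u\mapsto\Scal(\sigma_u)$ is elliptic and quasilinear of order $4$. Its linearization is $-\frac12\Delta^2$ plus an operator of order $2$.

Suppose that $\Ric(\sigma)=\lambda\sigma+dd^cF$. Then $\Ric(\sigma_u)=\lambda\sigma_u$ as soon as $\sigma_u>0$ and
\begin{equation}\label{MA}
P(u):=\log(\sigma_u^n/\sigma^n)+\lambda u-F=0.
\end{equation}

\subsection{Haefliger structures}

Let $\Gamma$ be the \'etale groupoid of germs of biholomorphisms of $\Cb^n$. Let $\Gc$ be an \'etale groupoid with the same objects, endowed with a functor to $\Gamma$ which is the identity on objects. A \emph{$\Gc$-structure} on a space consists of an open cover, maps from the open sets to $\Cb^n$, and a cocycle with values in $\Gc$ relating these maps. The derivative of the cocycle defines its \emph{normal bundle}. Concordance classes of $\Gc$-structures are classified by a space $B\Gc$ \cite{Haefliger}. A structure on a $2n$-manifold is \emph{regular} when the maps to $\Cb^n$ are local diffeomorphisms. It then defines a complex structure, whose tangent bundle is the normal bundle.

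\begin{thm}[Gromov--Phillips--Haefliger \cite{Haefliger, Landweber}]\label{GPH}
A $\Gc$-structure on an open $2n$-manifold is concordant to a regular one if its normal bundle is isomorphic, as a real bundle, to the tangent bundle.
\end{thm}

\subsection{Three flexibility theorems}

In the following statement, $\Sigma$ is the codimension one skeleton of a smooth triangulation of $M$. A \emph{symplectic immersion} is a map which pulls one symplectic form back to the other.

\begin{thm}[Gromov, Eliashberg--Mishachev]\label{hprin}\leavevmode
\begin{enumerate}
\item Let $f$ be a map from an $n$-manifold $W$ to a complex $n$-manifold $X$. Every isomorphism $TW\otimes\Cb\to f^*TX$ is homotopic, together with $f$, to the complexified differential of a totally real immersion \cite[Section 19.3]{EM}.
\item Given a section of the bundle of $2$-jets of functions on $M$ and a neighborhood of its image, there are a diffeomorphism $h$ isotopic to the identity and a function defined near $h(\Sigma)$ whose $2$-jet stays in this neighborhood \cite[Section 3.1]{EM}.
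\item Let $(Y,\sigma)$ be a symplectic $2n$-manifold and let $f$ be a map from a neighborhood of $\Sigma$ to $Y$. If $f^*[\sigma]=[\omega]$ and if $f^*TY$ and $TM$ are isomorphic there as symplectic bundles, then some neighborhood of $\Sigma$ has a symplectic immersion into $Y$ \cite[Section 3.4.2]{Gromov}, \cite[Section 16.4]{EM}.
\end{enumerate}
\end{thm}

\section{Homotopical interpretation}\label{sec2}

In this section, we turn the existence of a complex structure with a given $(1,1)$-class into a lifting problem, and we solve this problem. The strategy is that of Qian and Tang \cite{QT}, who treat the groupoid $\Gamma$: pass to a stable obstruction, make it rational by means of roots of unity, and detect it on coordinate tori. We have to carry along a real cohomology class, whose group of periods need not be finitely generated, and a volume form. We therefore give all the arguments.

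\subsection{The lifting problem}

We fix a $\Qb$-subspace $V\subset\Rb$ of countably infinite dimension. We regard it as a constant subsheaf of the sheaf $\Oc$ of holomorphic functions.

\begin{dei}
An arrow of the groupoid $\Gc$ with source $z\in\Cb^n$ is a pair $(g,h)$, where $g\in\Gamma$ has source $z$ and $h\in\Oc_z/V$. The composition is $(g',h')(g,h)=(g'g,\,h+h'\circ g)$. This is the \emph{general case}. In the \emph{unimodular case}, we require in addition that the Jacobian of $g$ be a constant in $D$.
\end{dei}

We treat the two cases together. Let $U'(m)$ be $U(m)$ in the general case. In the unimodular case, let it be $\det^{-1}(D)\subset U(m)$, topologized so that $SU(m)$ is open. Let $U'$ be the union of these groups. In the unimodular case, $BU'$ is the fiber of $c_1:BU\to K(\Qb,2)$. We get a map
$$
p:B\Gc\longrightarrow\Bc:=BU'\times K(V,2).
$$
Its first component classifies the normal bundle. The second one classifies the central extension of $\Gc$ by $V$ obtained by taking $h$ in $\Oc_z$. The fiber $\Phi$ of $\Bc\to BU$ is $K(V,2)$ in the general case and $K(\Qb,1)\times K(V,2)$ in the unimodular case.

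\begin{lem}\label{conn}
The fiber of $p$ is $(n-1)$-connected.
\end{lem}

\begin{proof}
We follow Landweber's argument \cite{Landweber}. Since $U/U(n)$ is $2n$-connected, we may replace $U'$ by $U'(n)$. The fiber then classifies the structures in which $h$ is lifted to $\Oc$ and the normal bundle has a trivialization $\theta$. In the unimodular case, the transition maps and $\theta$ have determinant $1$. Let $0\leq k<n$. We show that such a structure on $S^k$ is concordant to a constant one.

By Theorem \ref{GPH}, we may assume that it comes from a regular structure on $X=S^k\times\Rb^{2n-k}$. So $X$ is a complex manifold with an $\Oc$-torsor and a trivialization $\theta$ of $TX$. In the unimodular case, $\Omega:=\det\theta$ is a holomorphic volume form. Let $W$ be a tubular neighborhood of $S^k$ in $\Rb^n$. Theorem \ref{hprin} (1) gives a totally real immersion $j:W\to X$, homotopic to the projection onto $S^k$, such that $\theta\circ dj:W\to GL_n(\Cb)$ is null-homotopic. We take $j$ real analytic and extend it to a local biholomorphism. We may thus replace $X$ by a thin Stein tube around $S^k$ in $\Cb^n$, with $\theta$ homotopic to the standard trivialization. The torsor is trivial by Cartan's Theorem B. In the general case, the structure is therefore concordant to the restriction of the standard structure of $\Cb^n$, and we are done.

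In the unimodular case, $\Omega=e^fdz$ with $f$ holomorphic. After shrinking the tube, we approximate the path $e^{tf}dz$ by a piecewise linear path $\Omega_t$ of holomorphic volume forms with the same ends. Since $X$ is Stein and $H^n(X;\Cb)=0$, on each segment $\partial_t\Omega_t=d\beta$ with $\beta$ holomorphic. Define $\xi_t$ by $\iota_{\xi_t}\Omega_t=-\beta$. The local flows of $\partial_t+\xi_t$ are holomorphic and carry the forms $\Omega_t$ to each other. They define a concordance from $(X,\Omega)$ to $(X,dz)$, along which we rescale $\theta$. At the end, $\theta$ is a map to $SL_n(\Cb)$ which is null-homotopic in $GL_n(\Cb)$, hence in $SL_n(\Cb)$.
\end{proof}

Our aim is the following statement.

\begin{prop}\label{lift}
Every map to $\Bc$ from a CW complex of dimension at most $2n-1$ lifts up to homotopy through $p$.
\end{prop}

For $n=1$, this follows from Lemma \ref{conn}. We assume $n\geq2$ until the end of its proof.

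\subsection{The obstruction class}

We use spectra parametrized by $\Bc$, see \cite{MS}. For a space $Z$ over $\Bc$, let $[Z]$ be its fiberwise suspension spectrum, with disjoint base points, and let $[Z]_\Qb$ be its rationalization. Let $\tau$ be the fiberwise truncation which keeps the homotopy groups of degree less than $2n$. We set
$$
\Cc:=\tau\operatorname{cofiber}\big([B\Gc]\to[\Bc]\big).
$$
We denote by $\hh(Z)$ and $\hh_\Qb(Z)$ the groups of homotopy classes of maps $[Z]\to\Cc$ and $[Z]_\Qb\to\Cc$. They depend only on the truncations of the sources, and there is a natural map $\hh_\Qb(Z)\to\hh(Z)$. Let $\delta\in\hh(\Bc)$ be the class of the canonical map.

\begin{lem}[see \cite{KlW, QT}]\label{stable}
If $\delta=0$, then Proposition \ref{lift} holds.
\end{lem}

\begin{proof}
Let $\mathcal T\to\Bc$ be the fibration whose fiber at $b$ is the space of null-homotopies of $\delta_b$. It has a section when $\delta=0$. There is a canonical map $B\Gc\to\mathcal T$ over $\Bc$. On a fiber $F$ of $p$, it is the map $F\to\Omega^\infty\tau_{\leq2n-2}\Sigma^\infty F$. This map is $(2n-1)$-connected by Lemma \ref{conn} and Freudenthal's theorem. So maps to $\mathcal T$ from complexes of dimension at most $2n-1$ lift to $B\Gc$.
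\end{proof}

Let $N=T^n\rtimes\Sb_n\subset U(n)$ be the normalizer of the diagonal torus. Let $Y$ be one of the spaces $BT^n$, $BN$ and $BT^\infty$ over $BU$, and write $\widehat Y:=Y\times_{BU}\Bc$.

\begin{dei}
A \emph{partial lift} of $Y$ is a map $u:Z\to Y\times_{BU}B\Gc$ such that the fiber of $Z\to Y$ is connected, has fundamental group $\Qb^n$, and has no homotopy in degrees $2,\dots,2n$.
\end{dei}

Concretely, $u$ consists of a principal bundle on $Z$, a $\Gc$-structure on $Z$, and a stable isomorphism between the associated vector bundle and the normal bundle.

\begin{lem}\label{class}
A partial lift $u$ determines a class $o(u)\in\hh_\Qb(\widehat Y)$ such that:
\begin{enumerate}
\item the image of $o(u)$ in $\hh(\widehat Y)$ is the pullback of $\delta$;
\item the pullback of $o(u)$ to $Z$ is zero;
\item $o(u)$ is natural for maps $Y'\to Y$ over $BU$ and $Z'\to Z$ which commute up to homotopy with the partial lifts.
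\end{enumerate}
\end{lem}

\begin{proof}
Let $F_Z$ be the fiber of $Z\to Y$. The fiber $F'$ of $Z\to\widehat Y$ is the fiber of a map $F_Z\to\Phi$. In the unimodular case, the composite $\pi_2Y\to\pi_1F_Z\to\pi_1\Phi=\Qb$ is $c_1$, which is not zero. So $\pi_1F_Z=\Qb^n$ surjects onto $\pi_1\Phi$. In both cases, $F'$ is therefore connected, it has no homotopy in degrees $2,\dots,2n$, and $\pi_1F'$ is an extension of a $\Qb$-vector space by $V$. For each prime $\ell$, the reduced mod $\ell$ homology of $F'$ then vanishes in degrees at most $2n$.

Let $R$ be the cofiber of $[Z]\to[\widehat Y]$. By the Serre spectral sequence, its fibers have no mod $\ell$ homology in degrees at most $2n$. Hence their homotopy groups of degree less than $2n$ are uniquely divisible, that is, $\tau R\simeq\tau R_\Qb$. The square formed by $Z\to\widehat Y$ and $B\Gc\to\Bc$ gives a map $R\to\Cc$, which thus extends uniquely to $R_\Qb$. We define $o(u)$ as the composite $[\widehat Y]_\Qb\to R_\Qb\to\Cc$. The three properties follow from the construction.
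\end{proof}

We will detect classes with the next lemma. We call a space $W$ over $\Bc$ \emph{split} if, in each degree less than $2n$, the rational cohomology of its fiber is finite dimensional and comes from $W$.

\begin{lem}\label{detect}
Let $W_\alpha\to W$ be maps over $\Bc$ with split sources. Assume that they are jointly surjective on the rational homology of the fibers in degrees less than $2n$. Then $\hh_\Qb(W)\to\prod_\alpha\hh_\Qb(W_\alpha)$ is injective.
\end{lem}

\begin{proof}
Choose cohomology classes on $W_\alpha$ which restrict to a basis for the fiber in degrees less than $2n$. They identify $\tau[W_\alpha]_\Qb$ with a sum of suspensions of the constant spectrum $H\Qb$. So $\bigoplus_\alpha\tau[W_\alpha]_\Qb$ is such a sum, and it surjects onto $\tau[W]_\Qb$ on the homotopy of a fiber. A partial sum maps bijectively on this fiber, and so on every fiber since $\Bc$ is connected. The map $\bigoplus_\alpha\tau[W_\alpha]_\Qb\to\tau[W]_\Qb$ therefore has a section.
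\end{proof}

\subsection{The toric model}

Let $e_1,e_2,\dots$ be the elementary symmetric polynomials. In the general case, set $m_0=2n$ and let $\mathfrak k\subset\Qb^{m_0}$ be a generic subspace of dimension $n$. In the unimodular case, set $m_0=2n-1$ and let $\mathfrak k$ be a generic subspace of dimension $n-1$ of the hyperplane $\{e_1=0\}$. By a dimension count, $\mathfrak k\otimes\Cb$ meets the cone $\{e_1=\dots=e_n=0\}$ and each coordinate $n$-plane only at $0$. Hence $e_1,\dots,e_n$, resp.\ $e_2,\dots,e_n$, is a regular sequence of polynomials on $\mathfrak k$.

The lattice $\Lambda:=\Zb^{m_0}/(\mathfrak k\cap\Zb^{m_0})$ has rank $n$. Any $n$ of the images $v_1,\dots,v_{m_0}$ of the basis vectors are independent. We extend them to an infinite sequence $(v_i)$ in $\Lambda$ with the same property. In the unimodular case, $e_1$ descends to $\Lambda$ and we choose $e_1(v_i)=1$ for all $i$. We also set $a_i=0$ for $i\leq m_0$, and we let $(a_i)_{i>m_0}$ be a basis of $V$.

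We now imitate the quotient construction of toric varieties \cite{Cox}. For $m\geq m_0$, the $v_i$ define a surjection $v:(\Cb^*)^m\to\Lambda\otimes\Cb^*$ with connected kernel. Let $G_m:=v^{-1}(\Lambda\otimes D)$, topologized so that this kernel is open. It acts with discrete stabilizers on
$$
\Omega_m:=\{z\in\Cb^m\ :\ \text{at most $n$ coordinates of $z$ vanish}\}.
$$
The complement of $\Omega_m$ has complex codimension $n+1$, so $\Omega_m$ is $2n$-connected. We embed $\Omega_m$ in $\Omega_{m+1}$ by $z\mapsto(z,1)$, and we let $\Xc$ be the telescope of the Borel constructions $\Xc_m:=\Omega_m\times_{G_m}EG_m$. Then
\begin{equation}\label{piX}
\pi_1\Xc=\Lambda\otimes D,\qquad\pi_2\Xc=\Big\{x\in\Zb^{(\infty)}:\sum x_iv_i=0\Big\},\qquad\pi_i\Xc=0\quad(3\leq i\leq2n),
\end{equation}
and $\pi_1\Xc$ acts trivially on $\pi_2\Xc$. The coordinates of $G_m$ define line bundles $L_i$, hence a map $\Xc\to BT^\infty$. Up to degree $2n$, its fiber is the homotopy quotient of $\Lambda\otimes\Cb^*$ by $\Lambda\otimes D$, which is a $K(\Qb^n,1)$.

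For each set $I$ of $n$ indices, consider the slice $S_I:=\{z:z_i=1\text{ for }i\notin I\}\cong\Cb^n$. The slices are transverse to the orbits and meet all of them. So $\Xc$ is the classifying space of the \'etale groupoid induced on $\coprod_IS_I$. Each arrow of this groupoid extends uniquely to a germ $z\mapsto t(z)z$ between slices, with $t$ a holomorphic map to some $G_m$. We send it to the pair
$$
g(z):=t(z)z,\qquad h(z):=\frac1{2\pi i}\sum_ja_j\log t_j(z)\in\Oc/V.
$$
This defines a functor to $\Gc$ in the general case. In the unimodular case, multiply the invariant volume form of $\Lambda\otimes\Cb^*$ by the character $e_1$ and pull it back by $v$. The result is invariant under $G_m$ up to roots of unity, and it restricts to $\det(v_i)_{i\in I}\,dz$ on $S_I$. After rescaling the coordinates of each slice by a homothety, the Jacobians lie in $D$ as required.

So $\Xc$ carries a $\Gc$-structure. The induced map $\pi_2\Xc\to V$ is $x\mapsto\pm\sum a_ix_i$. It is rationally onto, with rational kernel $\mathfrak k$. On $\Xc_m$, the normal bundle $\nu$ fits into the Euler sequence
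$$
0\to\operatorname{Lie}(G_m)\to L_1\oplus\dots\oplus L_m\to\nu\to0,
$$
whose first term is trivial. The resulting stable isomorphisms are compatible up to homotopy when $m$ increases. We have obtained a partial lift $u_\Xc$ of $BT^\infty$.

\begin{lem}\label{Xsplit}
The space $\Xc$ over $\Bc$ is split.
\end{lem}

\begin{proof}
Let $F_1$ be the fiber of $\Xc\to K(V,2)$. In the unimodular case, replace it by the covering with group $D$ defined by the Jacobians. This covering is connected, since the subgroup $D^I\subset G_m$ fixes the origin of $S_I$ and acts there with all determinants in $D$. By (\ref{piX}), the group $\pi_1F_1$ is locally finite and acts trivially on $\pi_2F_1$. Moreover $\pi_2F_1\otimes\Qb=\mathfrak k$, and $\pi_iF_1=0$ for $3\leq i\leq2n$. Up to degree $2n$, the rational cohomology of $F_1$ is therefore the ring of polynomials on $\mathfrak k$.

The fiber of $\Xc\to\Bc$ is a principal bundle over $F_1$ with group $U$, resp.\ $SU$, whose Chern classes are the $e_j$. In degrees less than $2n$, its rational cohomology is computed by the Koszul complex of $e_1,\dots,e_n$, resp.\ $e_2,\dots,e_n$. This sequence is regular. So the cohomology is a quotient of the polynomial ring, and it is generated by the classes $c_1(L_i)$.
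\end{proof}

\subsection{Vanishing of the obstruction}

\begin{proof}[Proof of Proposition \ref{lift}]
The discrete groups $D^n$ and $D^n\rtimes\Sb_n$ act linearly on $\Cb^n$. With $h=0$, this gives $\Gc$-structures on their classifying spaces. We get partial lifts $u_T$ of $BT^n$ and $u_N$ of $BN$, and $o(u_N)$ pulls back to $o(u_T)$.

The space $U/U(n)$ is $2n$-connected, and $U(n)/N$ is a rationally acyclic closed manifold, of Euler characteristic $1$. It follows that $\hh_\Qb(\Bc)\to\hh_\Qb(\widehat{BN})$ is bijective. By the Becker--Gottlieb transfer \cite{BG, MS}, it also follows that $\hh(\Bc)\to\hh(\widehat{BN})$ is injective. Let $\gamma\in\hh_\Qb(\Bc)$ be the class which pulls back to $o(u_N)$.

For each $I$, identify $T^n$ with the coordinate torus $T^I\subset T^\infty$. The group $D^I$ fixes the origin of $S_I$, which gives a map $BD^n\to\Xc$. This group acts linearly on $S_I$, and $h=0$ for its elements because $V$ is a $\Qb$-vector space. Along $BD^n$, the Euler sequence identifies $\nu$ with $\bigoplus_{i\in I}L_i$, and $\operatorname{Lie}(G_m)$ with the trivial bundle $\bigoplus_{i\notin I}L_i$ through a constant matrix. Since the complex linear groups are connected, $u_\Xc$ and $u_T$ are compatible up to homotopy. By Lemma \ref{class} (3), the classes $o(u_\Xc)$ and $\gamma$ have the same pullback to each $\widehat{BT^I}$.

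For $m\geq n$, the fiber $U/T^m$ of $\widehat{BT^m}\to\Bc$ has the cohomology of the flag manifold $U(m)/T^m$ in degrees less than $2n$. So the $\widehat{BT^I}$ are split. By Lemma \ref{flag} and passage to the limit in $m$, the maps $\widehat{BT^I}\to\widehat{BT^\infty}$ satisfy the hypothesis of Lemma \ref{detect}. Therefore $o(u_\Xc)$ is the pullback of $\gamma$.

By Lemma \ref{class} (2), $\gamma$ vanishes on $\Xc$. Lemmas \ref{Xsplit} and \ref{detect}, applied to $\Xc\to\Bc$, give $\gamma=0$. By Lemma \ref{class} (1), $\delta$ vanishes on $\widehat{BN}$. Hence $\delta=0$, and Lemma \ref{stable} applies.
\end{proof}

\begin{thm}\label{complex}
Let $(M,J_0)$ be an open almost complex manifold and let $a\in H^2(M;\Rb)$. There are a complex structure $J$ with $(TM,J)\cong(TM,J_0)$ and a closed real $(1,1)$-form in the class $a$. If $c_1(J_0)=0$ in $H^2(M;\Rb)$, we can choose $J$ so that, in addition, some volume form $\mu$ satisfies $\Ric(\mu)=0$.
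\end{thm}

\begin{proof}
The group $H_2(M;\Zb)$ is countable, so $a$ comes from $H^2(M;V)$ for some $V$ as above. If $c_1$ vanishes over $\Rb$, it vanishes over $\Qb$ and we use the unimodular case. We get a map $M\to\Bc$. An open $2n$-manifold has the homotopy type of a complex of dimension at most $2n-1$. So this map lifts to $B\Gc$, and stably isomorphic complex bundles of rank $n$ over $M$ are isomorphic. Theorem \ref{GPH} makes the resulting $\Gc$-structure regular, which defines $J$.

The functions $\operatorname{Im}h_{ij}$ of the cocycle are well defined and pluriharmonic. Write $\operatorname{Im}h_{ij}=\varphi_j-\varphi_i$ with $\varphi_i$ smooth. The forms $dd^c\varphi_i$ glue to a closed $(1,1)$-form. Since $d^c\operatorname{Im}h=-\frac12d\operatorname{Re}h$, its class is $\pm a/2$, and we rescale it. In the unimodular case, the forms $|dz|^2$ of the charts glue to $\mu$.
\end{proof}

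\section{Symplectic forms are K\"ahler near a skeleton}\label{sec3}

We fix a smooth triangulation of $M$, with codimension one skeleton $\Sigma$. In this section, we solve our problems near $\Sigma$. We begin with the Monge--Amp\`ere equation.

\begin{prop}\label{skeletonMA}
Let $(Y,\sigma)$ be an open K\"ahler manifold, $F$ a smooth function and $\lambda\in\Rb$. Let $(S_j)$ be a locally finite family of smoothly embedded closed simplices of real codimension one in $Y$. Then Equation (\ref{MA}) has a smooth solution with $\sigma_u>0$ near $\bigcup_jS_j$.
\end{prop}

\begin{proof}
Suppose that $u$ is smooth on $Y$, that $\sigma_u>0$, and that $P(u)=0$ near a compact set $A$. Let $S$ be one of the simplices. We modify $u$ in two steps so that the equation holds near $A\cup S$.

We first solve it on $S$. Extend $S$ to a slightly larger hypersurface $S'$, with a collar coordinate $t$. Along $S'$, we have $(\sigma_u+b\,dt\wedge d^ct)^n=(1+qb)\sigma_u^n$ for a smooth function $q>0$. Let $\chi$ be a function with compact support on $S'$, equal to $1$ on $S$, and define $b$ on $S'$ by $1+qb=e^{-\chi P(u)}$. The support of $b$ is compact and disjoint from $A$, and $\sigma_u+b\,dt\wedge d^ct>0$ along $S'$. For $\varepsilon>0$, choose $\psi$ supported in $[-\varepsilon,\varepsilon]$ and equal to $t^2/2$ near $0$, with $|\psi|,|\psi'|\leq\varepsilon$ and $-\varepsilon\leq\psi''\leq1$. Set $u':=u+b\psi(t)$. Then
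$$
\sigma_{u'}=\sigma_u+b\,\psi''(t)\,dt\wedge d^ct+O(\varepsilon),
$$
and the error vanishes on $S'$. For small $\varepsilon$, this form is positive by convexity. Moreover $u'=u$ near $A$, and $P(u')=0$ on $S$.

Let now $\chi_r$ be supported within distance $r$ of $S$ and equal to $1$ near $S$, with gradient $O(1/r)$. The function $\chi_rP(u')$ is $O(r)$ and has bounded gradient, so it tends to $0$ in $C^{0,1/2}$. Let $\Omega$ be a compact domain with smooth boundary which contains $A\cup S$ in its interior. By Lemma \ref{inverse}, the linearization $\frac12\Delta+\lambda$ of $P$ at $u'$ has a bounded right inverse $C^{0,1/2}(\Omega)\to C^{2,1/2}(\Omega)$. For small $r$, the implicit function theorem gives $w$, as small as we wish in $C^{2,1/2}$, such that
$$
P(u'+w)=(1-\chi_r)P(u')\quad\text{on }\Omega.
$$
The function $w$ is smooth in the interior. We cut it off near $\partial\Omega$. Then $u'+w$ is the required modification.

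We apply this to $S_1,S_2,\dots$, starting from $u=0$ and $A=\emptyset$. Each time, we replace $A$ by a compact neighborhood of $A\cup S$ near which the equation holds. A given compact set meets the supports of only finitely many terms $b\psi$, if these are chosen close to the simplices. If the terms $w$ decrease fast enough, the sequence converges locally in $C^{2,1/2}$ to a function $u$ with $\sigma_u>0$. It solves (\ref{MA}) on the union of the interiors of the sets $A$, and it is smooth there by elliptic regularity.
\end{proof}

\begin{thm}\label{local}
Let $(M,\omega)$ be an open symplectic manifold. Some neighborhood of $\Sigma$ has a K\"ahler structure with K\"ahler form $\omega$. If $2\pi c_1=\lambda[\omega]$ in $H^2(M;\Rb)$, we can choose it with Ricci form $\lambda\omega$.
\end{thm}

\begin{proof}
We apply Theorem \ref{complex} to an almost complex structure compatible with $\omega$. We get a complex structure $J$ and a closed $(1,1)$-form $\sigma_0$ in the class $[\omega]$. If $2\pi c_1=\lambda[\omega]$, we can arrange that $\Ric(\mu)=\lambda\sigma_0$ for some volume form $\mu$. For $\lambda=0$, this is part of Theorem \ref{complex}. For $\lambda\neq0$, we take any $\mu$ and replace $\sigma_0$ by $\Ric(\mu)/\lambda$.

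The value of $dd^cu$ at a point is a surjective linear function of the $2$-jet of $u$. So there is a section of the bundle of $2$-jets which satisfies the open condition $\sigma_0+dd^cu>0$. Theorem \ref{hprin} (2) provides a diffeomorphism $h$ isotopic to the identity and a K\"ahler form $\sigma=\sigma_0+dd^cu_0$ on a neighborhood $Y$ of $h(\Sigma)$. If $\Ric(\mu)=\lambda\sigma_0$, then $\Ric(\sigma)=\lambda\sigma+dd^cF$ with $F=\log(\mu/\sigma^n)-\lambda u_0$. In this case, we use Proposition \ref{skeletonMA} and shrink $Y$ to obtain $\Ric(\sigma)=\lambda\sigma$, without changing the class of $\sigma$.

Near $\Sigma$, we have $h^*[\sigma]=[\omega]$. The bundles $h^*TY$ and $TM$ are isomorphic as complex bundles, hence as symplectic bundles. By Theorem \ref{hprin} (3), a neighborhood of $\Sigma$ has a symplectic immersion into $(Y,\sigma)$. It is a local diffeomorphism, and we pull $J$ back by it.
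\end{proof}

\section{Globalisation}\label{sec4}

It remains to cross the simplices of top dimension. We cut them into bumps and we wind each bump inside the region already treated. This is enough for the Einstein equation, which is invariant under symplectic immersions. For the scalar curvature, we add a correction after each bump.

\subsection{Bumps}

We number the closed $2n$-simplices $C_1,C_2,\dots$ so that each $C_j$ shares a face $F_j$ of codimension one with a later simplex. To do so, exhaust the dual graph by finite sets $\mathcal A_i$ whose complements have only infinite components, starting with $\mathcal A_0=\emptyset$. Then list $\mathcal A_{i+1}\setminus\mathcal A_i$ by decreasing distance to the complement of $\mathcal A_{i+1}$, distances being measured outside $\mathcal A_i$. We set
$$
E_0:=\Sigma\setminus\bigcup_j\mathring F_j,\qquad A_j:=C_1\cup\dots\cup C_j,\qquad E_j:=E_0\cup A_j.
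$$
These sets are closed, the interiors of the $A_j$ exhaust $M$, and $E_{j-1}\cap C_j=\partial C_j\setminus\mathring F_j$.

\begin{dei}
A \emph{box} for a closed set $E\subset M$ is a chart $Q=(-a,a)\times(-b,b)\times B$, with $B$ a ball of $\Rb^{2n-2}$ and coordinates $(x,y,z)$, in which $\omega=dx\wedge dy+\omega_{\mathrm{std}}$ and $E\cap Q=\{y\leq0\}$. An inclusion of closed sets $E\subset E'$ is a \emph{bump} if $E'\setminus E$ is relatively compact in a box for $E$.
\end{dei}

\begin{lem}\label{bumps}
For every neighborhood $O$ of $E_{j-1}$, there is a finite chain of bumps $E^0\subset\dots\subset E^r=E_j$ with $E_{j-1}\subset E^0\subset O$. The lower halves of the boxes lie in $C_j$.
\end{lem}

\begin{proof}
We identify $C_j\setminus E_{j-1}$ with the half-space $\{t\leq0\}$ of $\Rb^{2n-1}\times\Rb$, and we extend these coordinates slightly across $\mathring F_j$. The set $C_j\setminus O$ is compact. So it lies in $\{t>-\beta\}$ for some smooth $\beta\geq0$ with compact support on $\Rb^{2n-1}$. For $-\beta\leq g\leq0$, set $E(g):=E_{j-1}\cup\{t\leq g\}$. The path $g_\theta:=(\theta-1)\beta$, for $\theta\in[0,1]$, goes from $E(g_0)\subset O$ to $E(g_1)=E_j$.

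The function $y=t-g$ can be completed to Darboux coordinates, continuously in $g$. Fix $\theta_0$. Each point of the graph of $g_{\theta_0}$ thus has a neighborhood which is relatively compact in a box for $E(g)$, for every $g$ sufficiently $C^\infty$-close to $g_{\theta_0}$. Choose a finite partition of unity $(\chi_l)$ on the support of $\beta$ such that the graph over the support of each $\chi_l$ lies in one of these neighborhoods. For $\theta<\theta'$ close to $\theta_0$, the functions $g_\theta+(\theta'-\theta)(\chi_1+\dots+\chi_l)\beta$ define a chain of bumps from $E(g_\theta)$ to $E(g_{\theta'})$. We conclude by compactness of $[0,1]$.
\end{proof}

\subsection{Winding and Einstein metrics}\label{winding}

\begin{lem}\label{strip}
For $a,\varepsilon>0$, there is an area-preserving immersion
$$
\psi:(-a,a)\times(0,\infty)\longrightarrow(-a,a)\times(0,\varepsilon)
$$
which is the identity for $y\leq\varepsilon/4$. For large $y$, it is invariant under a map $(x,y)\mapsto(x,y+\ell(x))$ with $\ell$ smooth and positive.
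\end{lem}

\begin{proof}
Let $\gamma$ be an immersed curve in the target, with $\gamma(y)=(0,y)$ for $y\leq\varepsilon/2$, which is periodic for large $y$. Let $\nu$ be its unit normal, equal to $(1,0)$ at the start. Let $w$ be a positive function, at most $1$, equal to $1$ for $y\leq\varepsilon/4$ and to a small constant for $y\geq\varepsilon/2$. Then $\psi_0(x,y):=\gamma(y)+x\,w(y)\nu(y)$ takes its values in the target and has a positive Jacobian $\jmath$, periodic for large $y$. The map $\kappa(x,y):=(x,\int_0^y\jmath(x,y')dy')$ is a diffeomorphism of the half-strip with the same Jacobian. We set $\psi:=\psi_0\circ\kappa^{-1}$.
\end{proof}

Let $E\subset E'$ be a bump and let $O$ be a neighborhood of $E$. In the box, choose $a_1<a_2<a$, $b_1<b_2<b$ and balls $B_1\Subset B_2\Subset B$ such that
$$
E'\setminus E\subset[-a_1,a_1]\times(0,b_1]\times\overline{B_1}.
$$
Choose $\varepsilon<b_1$ such that the slab $\Pi:=[-a_2,a_2]\times[0,\varepsilon]\times\overline{B_2}$ lies in $O$, and set $y_0:=\varepsilon/8$. We call
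$$
W:=(-a_2,a_2)\times(0,\infty)\times B_2
$$
the \emph{tail}. Let $O'\subset O$ be a neighborhood of $E$ whose closure misses $[-a_2,a_2]\times[y_0,b_2]\times\overline{B_2}$. We glue the open subset $O'\cup(W\cap\{y<b_2\})$ of $M$ to $W$ along $W\cap\{y<b_2\}$. The result is an open symplectic manifold $X$ which contains a neighborhood of $E'$. With $\psi$ as in Lemma \ref{strip} for $a_2$ and $\varepsilon$, we obtain a symplectic immersion
\begin{equation}\label{r}
r:X\to O,\qquad r=\mathrm{id}\ \text{ on }O',\qquad r=\psi\times\mathrm{id}\ \text{ on }W.
\end{equation}

\begin{prop}\label{fold}
For every neighborhood $O$ of $\Sigma$, there is a symplectic immersion $M\to O$.
\end{prop}

\begin{proof}
Let $\phi$ be a symplectic immersion into $O$ defined near $E$, and let $E\subset E'$ be a bump. We construct $r$ with values in the domain of $\phi$. Then $\phi\circ r$ is defined near $E'$ and equals $\phi$ on $E$. We start with the inclusion of a neighborhood of $E_0$. By Lemma \ref{bumps}, we get symplectic immersions $\phi_j$ defined near $E_j$, with $\phi_j=\phi_{j-1}$ on $E_{j-1}$. This sequence is locally stationary.
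\end{proof}

\begin{thm}\label{einstein}
An open symplectic manifold $(M,\omega)$ has a K\"ahler structure with Ricci form $\lambda\omega$ if, and only if, $2\pi c_1(M,\omega)=\lambda[\omega]$ in $H^2(M;\Rb)$.
\end{thm}

\begin{proof}
The condition is necessary since the Ricci form represents $2\pi c_1$. If it holds, we pull back the structure of Theorem \ref{local} by the immersion of Proposition \ref{fold}.
\end{proof}

\begin{rem}
If $c_1=0$ in $H^2(M;\Zb)$, the map $M\to\Bc$ can be taken through $BSU\times K(V,2)$. Then $\mu=|\Omega|^2$ for a holomorphic volume form $\Omega$, which has constant norm for the Ricci-flat metric. So the holonomy lies in $SU(n)$. In particular, every open symplectic $4$-manifold with $c_1=0$ is hyperk\"ahler, with $\omega$ as one of its K\"ahler forms.
\end{rem}

\subsection{Scalar curvature on thin sets}

Let $(X,J,\sigma)$ be an open K\"ahler manifold with scalar curvature $s_0$, and let $Z\subset X$ be closed. We denote by $Z_t$ the $t$-neighborhood of $Z$. We say that the geometry is \emph{bounded along $Z$} if there is $\rho>0$ with the following properties. The closed balls of radius $10\rho$ centered on $Z$ are compact, and on $Z_{10\rho}$ the injectivity radius is bounded below and the curvature is bounded with all its derivatives.

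\begin{prop}\label{thin}
Assume that the geometry is bounded along $Z$. Let $A$ and $T_k$, for $k\geq1$, be compact subsets of $Z$ such that
$$
\eta_k:=\sup_{x\in X}\operatorname{vol}\big(T_k\cap B(x,\rho)\big)\longrightarrow0.
$$
Let $s_k$ be uniformly bounded smooth functions, defined near $A\cup T_k$, and equal to $s_0$ on $A$ and near $A\setminus T_k$. For large $k$, there is a K\"ahler structure $J_k$ on $(X,\sigma)$ whose scalar curvature is $s_k$ near $A\cup T_k$. Moreover, $J_k\to J$ smoothly on the compact subsets of the interior of $A$.
\end{prop}

\begin{proof}
Fix $p>2n$ and set $\alpha:=1-2n/p$. For functions with compact support in $Z_{3\rho}$, we use the norms
$$
\|f\|:=\sup_x\|f\|_{L^p(B(x,\rho))},\qquad\|u\|_4:=\sum_{l\leq4}\|\nabla^lu\|.
$$
The constants below do not depend on $k$. By the Sobolev inequality, $\|u\|_{C^{3,\alpha}}\leq c\|u\|_4$.

\emph{The equation.} For $\|u\|_4$ small, let $\Phi_u$ be the time one map of Moser's vector field $\xi_t$, defined by $\iota_{\xi_t}\sigma_{tu}=-d^cu$. It is $C^1$-close to the identity and $\Phi_u^*\sigma_u=\sigma$. When $u$ is smooth, $\Phi_u^*J$ is a K\"ahler structure on $(X,\sigma)$ with scalar curvature $\Scal(\sigma_u)\circ\Phi_u$. We separate the linear part in
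$$
\Scal(\sigma_u)-s_0\circ\Phi_u^{-1}=Lu+Q(u).
$$
Here $L$ is $-\frac12\Delta^2$ plus an operator of order $2$. The remainder is affine in $\nabla^4u$ and satisfies $|Q(u)|\leq c\|u\|_{C^3}(\|u\|_{C^3}+|\nabla^4u|)$. So $\|Q(u)\|\leq c\|u\|_4^2$.

\emph{A parametrix.} Cover $Z_{2\rho}$, with bounded multiplicity, by balls of a fixed small radius. On these balls, $L$ has uniformly bounded right inverses $G_i:L^p\to W^{4,p}$. Take a subordinate partition of unity $(\chi_i)$ on $Z_{2\rho}$, and functions $\chi_i'$ supported in the balls and equal to $1$ on a uniform neighborhood of the support of $\chi_i$, all with uniformly bounded derivatives. For $f$ with compact support in $Z_{2\rho}$, set $G_0f:=\sum\chi_i'G_i(\chi_if)$. Then
$$
LG_0f=f+K_0f,\qquad K_0f:=\sum_i[L,\chi_i']G_i(\chi_if).
$$
Near the support of $d\chi_i'$, the function $G_i(\chi_if)$ lies in the kernel of $L$. So $K_0f$ is smooth and $\|K_0f\|_{C^1}\leq c\|f\|$. Fix a compact neighborhood $\Omega\subset Z_\rho$ of $A$, and let $R$ be the operator of Lemma \ref{inverse} for $\Omega$ and $Z_\rho$. We set $G:=G_0-RK_0$ and $K:=K_0-LRK_0$. Then $Gf$ and $Kf$ have compact support, $Kf$ is smooth, and
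$$
LGf=f+Kf,\qquad Kf=0\ \text{ on }\Omega,\qquad\|Gf\|_4+\|Kf\|_{C^{0,1/2}}\leq c\|f\|.
$$

\emph{A fixed point.} We choose two smooth functions with values in $[0,1]$. The first one, $\zeta$, has compact support in $Z_{2\rho}$ and equals $1$ within distance $\rho$ of $A\cup T_k$. The second one, $\theta$, equals $1$ near $T_k$. Its support lies in the domain of $s_k$, is within distance $\rho/2$ of $T_k$, and exceeds $T_k$ by a volume less than $1/k$. For small $f$, with $u:=Gf$, we define
$$
\Psi(f):=-\zeta\,Q(u)+(\theta\circ\Phi_u^{-1})\,\big((s_k-s_0)\circ\Phi_u^{-1}-Kf\big).
$$
The last factor is uniformly bounded. Since $\Phi_u$ is $C^1$-close to the identity, $\|\theta\circ\Phi_u^{-1}\|\leq c\,\varepsilon_k$ with $\varepsilon_k:=(\eta_k+1/k)^{1/p}$. Hence $\|\Psi(f)\|\leq c_1(\|f\|^2+\varepsilon_k)$ for some constant $c_1$. For large $k$, the map $\Psi$ preserves the set of functions $f$ supported in $\operatorname{supp}\zeta$ with $\|f\|\leq2c_1\varepsilon_k$. This set is convex, and it is compact and metrizable for the weak topology of $L^p$. If a sequence of functions $f$ converges weakly, then $u$ converges in $C^3$, $\nabla^4u$ converges weakly, and $Kf$ and $\Phi_u^{-1}$ converge uniformly. So $\Psi$ is weakly continuous. The Schauder--Tychonoff theorem gives a fixed point $f$.

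\emph{Conclusion.} The corresponding function $u$ has compact support and satisfies on $X$
\begin{equation}\label{fixed}
Lu+\zeta Q(u)=(1-\theta\circ\Phi_u^{-1})\,Kf+\big(\theta\,(s_k-s_0)\big)\circ\Phi_u^{-1}.
\end{equation}
The left-hand side is quasilinear and elliptic. If $u$ is of class $C^{l,\alpha}$ with $l\geq3$, then $\Phi_u^{-1}$ is of class $C^{l-2}$. So the leading coefficients and the terms of order less than $4$ in (\ref{fixed}) are of class $C^{l-3,\alpha}$, and $u$ is of class $C^{l+1,\alpha}$. Thus $u$ is smooth, and we set $J_k:=\Phi_u^*J$.

Let $x$ be close to $A\cup T_k$. Then $\zeta=1$ at $\Phi_u(x)$, and by (\ref{fixed}) the scalar curvature of $J_k$ at $x$ is
$$
s_0(x)+(1-\theta(x))\,Kf(\Phi_u(x))+\theta(x)\big(s_k(x)-s_0(x)\big).
$$
Near $T_k$, we have $\theta=1$. Near $A\setminus T_k$, we have $s_k=s_0$, and $\Phi_u(x)\in\Omega$ for large $k$. In both cases, this expression is $s_k(x)$.

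Finally, $\|u\|_4\to0$, and on $\Phi_u(A)$ we have $\Scal(\sigma_u)=s_0\circ\Phi_u^{-1}$, an equation which does not involve $k$. Since $\Phi_u$ tends to the identity, we can repeat the regularity argument any fixed number of times on shrinking neighborhoods of a compact subset of the interior of $A$. It bounds each derivative of $u$ there, independently of large $k$. By interpolation, $u\to0$ smoothly on these sets, and so $J_k\to J$.
\end{proof}

\subsection{Prescribed scalar curvature}

\begin{thm}\label{main}
Let $(M,\omega)$ be an open symplectic manifold and let $s$ be a smooth function on $M$. There is a K\"ahler structure on $(M,\omega)$ whose scalar curvature is $s$.
\end{thm}

\begin{proof}
We construct K\"ahler structures $J^{(j)}$ near $E_j$ whose scalar curvature is $s$ near $A_j$. Theorem \ref{local} provides $J^{(0)}$. Assume that $J^{(j-1)}$ is constructed. We apply Proposition \ref{thin} to its domain, with $A=A_{j-1}$, $T_k=E_{j-1}\cap C_j$, $Z=A\cup T_k$ and $s_k=s$. Here $T_k$ does not depend on $k$ and has measure zero. We get a K\"ahler structure near $E_{j-1}$ with scalar curvature $s$ near $E_{j-1}\cap A_j$. By Lemma \ref{bumps}, applied to a small neighborhood of $E_{j-1}$, it is now enough to cross one bump.

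Let $E\subset E'$ be a bump of the chain. Let $J$ be a K\"ahler structure on a neighborhood $O$ of $E$, with scalar curvature $s$ near $E\cap A_j$. We perform the construction of Section \ref{winding}, with $\varepsilon$ so small that the scalar curvature is $s$ near the slab $\Pi$. We endow $X$ with $r^*J$, where $r$ is the immersion (\ref{r}), and we set
$$
A:=(E'\cap A_j)\setminus(W\cap\{y>y_0\}),\qquad Z:=A\cup\big([-a_1,a_1]\times[y_0,\infty)\times\overline{B_1}\big).
$$
The set $A$ is compact. Near it, $r$ is the identity and the scalar curvature is $s$. By the periodicity in Lemma \ref{strip}, the geometry is bounded along $Z$.

We now stretch the bump along the tail. Choose $\varphi_k$ with $\varphi_k(y)=y$ for $y\leq y_0$, with $1\leq\varphi_k'\leq k$, and with $\varphi_k'=k$ for $y\geq y_0+k^{-2}$. The formula
$$
\iota_k(x,y,z):=\big(x/\varphi_k'(y),\ \varphi_k(y),\ z\big)
$$
on $W$ extends by the identity to a symplectic embedding of $X$ into itself. We set
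$$
T_k:=\iota_k\big(E'\cap W\cap\{y\geq y_0\}\big),\qquad s_k:=s\circ\iota_k^{-1}.
$$
Then $A\cup T_k=\iota_k(E'\cap A_j)$. The compact set $T_k$ lies in the part of $Z$ where $y_0\leq y\leq y_0+1/k$ or $|x|\leq a_1/k$. By periodicity again, its volume in the balls of radius $\rho$ tends uniformly to $0$. The functions $s_k$ are uniformly bounded near $A\cup T_k$, and they equal $s$ on $A$ and near $A\setminus T_k$. So Proposition \ref{thin} applies. For large $k$, the K\"ahler structure $\iota_k^*J_k$ is defined near $E'$ and has scalar curvature $s$ near $E'\cap A_j$.

After finitely many bumps, we obtain $J^{(j)}$. In every application of Proposition \ref{thin}, the set $A$ contains $A_{j-1}$. So we can make $J^{(j)}-J^{(j-1)}$ smaller than $2^{-j}$ in the $C^j$ norm on any given compact subset of the interior of $A_{j-1}$. We choose these subsets so that they exhaust $M$. The sequence $J^{(j)}$ then converges smoothly on compact sets to an almost complex structure $J$ with vanishing Nijenhuis torsion. The form $\omega(\cdot,J\cdot)$ is symmetric, nonnegative and nondegenerate. It is therefore a K\"ahler metric, and its scalar curvature is $s$.
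\end{proof}

\appendix

\section{Flag manifolds}

The rational cohomology of $U(m)/T^m$ is the algebra $\mathrm R_m:=\Qb[x_1,\dots,x_m]/(e_1,\dots,e_m)$, where $x_i$ has weight $1$ and cohomological degree $2$. For a set $I$ of $n$ indices, setting the other variables to zero gives a map $\mathrm R_m\to\mathrm R_n$. The following lemma and its proof are due to Qian and Tang \cite[Lemma 4.2]{QT}.

\begin{lem}\label{flag}
For $m\geq n$, the map $\mathrm R_m\to\prod_I\mathrm R_n$ is injective in weights at most $n-1$.
\end{lem}

\begin{proof}
By descending induction on the number of variables, it is enough to prove that an element $f$ of weight $w\leq m-2$ is zero if it vanishes in each quotient $\mathrm R_m/(x_i)\cong\mathrm R_{m-1}$. By the Leray--Hirsch theorem, $\mathrm R_{m-1}$ is a free graded module over $\Qb[x]/(x^{m-1})$, for each of its variables $x$. So multiplication by $x$ is injective on elements of weight at most $m-3$. Suppose that $f=x_1\cdots x_lg$ with $l\leq w$. We reduce modulo $x_{l+1}$ and cancel $x_1,\dots,x_l$, which shows that $x_{l+1}$ divides $g$. In the end, $x_1\cdots x_{w+1}$ divides $f$, and $f=0$.
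\end{proof}

\section{Right inverses}

Let $X$ be an open Riemannian manifold. We consider a scalar operator $L$ with smooth coefficients, of one of two kinds. Either $L$ has order $m=2$ and is a nonzero multiple of $\Delta$ plus a constant, or it has order $m=4$ and is a nonzero multiple of $\Delta^2$ plus an operator of order $2$. The next lemma is a classical consequence of unique continuation.

\begin{lem}\label{inverse}
Let $\Omega\subset O\subset X$, with $\Omega$ compact and $O$ open. There is a continuous linear map $R:C^{0,1/2}_{\mathrm{loc}}(O)\to C^{m,1/2}(X)$ such that $LRf=f$ on $\Omega$. Its values are supported in a fixed compact subset of $O$, and $Rf$ is smooth when $f$ is.
\end{lem}

\begin{proof}
Choose a compact domain $\Omega'\subset O$ with smooth boundary, which contains $\Omega$ in its interior. Let $X'$ be the double of a slightly larger domain. We extend the metric and $L$ from $\Omega'$ to the closed manifold $X'$, keeping the form of $L$. The adjoint $L^*$ has the same form. If $L^*v=0$, set $w:=v$ when $m=2$, and $w:=(v,\nabla v,\Delta v)$ when $m=4$. In local coordinates, $|\Delta w|\leq c(|w|+|\nabla w|)$. Every component of $X'$ meets $X'\setminus\Omega$. So, by Aronszajn's theorem \cite{Aronszajn}, $v=0$ as soon as $v$ vanishes on $X'\setminus\Omega$.

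Hence there is a finite dimensional space $\mathcal W$ of smooth functions supported in $X'\setminus\Omega$ which is in duality with $\ker L^*$. Let $\chi$ be supported in the interior of $\Omega'$ and equal to $1$ near $\Omega$. Given $f$, there is a unique $g\in\mathcal W$ such that $\chi f+g$ is orthogonal to $\ker L^*$. We apply the Green operator of $L$ to $\chi f+g$ and multiply the result by $\chi$. This defines $Rf$, and the Schauder estimates give its continuity.
\end{proof}

\end{document}
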